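\documentclass[11pt,letterpaper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\newtheorem{introthm}{Theorem}
\renewcommand{\theintrothm}{\Alph{introthm}}
\newtheorem{introconjecture}[introthm]{Conjecture}
\newtheorem{introcor}[introthm]{Corollary}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{definition}[proposition]{Definition}
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\numberwithin{equation}{section}

\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\cInd}{c-Ind}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\Frob}{Frob}
\DeclareMathOperator{\tr}{tr}
\newcommand{\cO}{\mathcal{O}}
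\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Qpb}{\overline{\mathbb{Q}}_p}
\newcommand{\BdR}{B_{\mathrm{dR}}^+}
\newcommand{\hot}{\mathbin{\widehat{\otimes}}}
\newcommand{\wt}{\widetilde}
\newcommand{\ol}{\overline}

\title{Towards the Fontaine--Mazur conjecture for $\GL_2$ over CM fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that an irreducible, regular, geometric $p$-adic Galois representation of rank 2 of a totally real or CM field is potentially modular as soon as its Hodge--Tate weights have the necessary symmetry. Nothing is assumed about $p$, the residual representation, or the sign of the determinant.
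\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper is about the following case of the conjectures of Fontaine--Mazur \cite{FM} and Langlands.

\begin{introconjecture}\label{conjA}
Let $p$ be a prime, let $F$ be a totally real or CM field, and let $\rho : G_F \to \GL_2(\Qpb)$ be continuous and irreducible. Assume that:
\begin{enumerate}
\item $\rho$ ramifies at only finitely many places.
\item $\rho$ is de Rham at the places above $p$, and for every embedding $\tau : F \to \Qpb$ its two $\tau$-Hodge--Tate weights differ by an integer $k_\tau > 0$.
\end{enumerate}
Then $\rho$ is modular.
\end{introconjecture}

(Our conventions are collected in \S\ref{notation}.) Most work on this conjecture needs a hypothesis on the residual representation $\ol\rho$. Thorne \cite{Tho} recently dispensed with all such hypotheses, and proved potential modularity, when $F$ is totally real and $\rho$ is totally odd, potentially crystalline and ordinary with weights $\{0,1\}$. Dotto and Thorne \cite{DT} then proved modularity for many residually reducible ordinary $\rho$ of higher weight, with $F$ totally real and $p$ odd. Jiang \cite{Jia} treats general de Rham representations of totally real fields when $p$ is inert and $\ol\rho$ is irreducible, modular and suitably generic. For odd representations of $G_\Q$, the last open prime, $p=2$, is the subject of \cite{Ope}. Over CM fields, the results we know of require either a compatible system or an irreducible residual representation with large image \cite{ACC,CN,Qia,BCGNT}. We prove the following.

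\begin{introthm}\label{thmB}
Let $F$, $p$ and $\rho$ be as in Conjecture \ref{conjA}, and suppose that $k_\tau = k_{\tau c}$ for every $\tau$, where $c$ is complex conjugation on $F$. Then $\rho$ is potentially modular: there is a finite extension $F'/F$, totally real if $F$ is totally real and CM otherwise, such that $\rho|_{G_{F'}}$ is modular.
\end{introthm}

The condition $k_\tau = k_{\tau c}$ is necessary for the conclusion, by Clozel's purity lemma \cite{Clo} and \cite[Theorem 1.2.1]{AHTW}. It holds in parallel weight, and it is empty when $F$ is totally real. In that case we obtain the main theorem of \cite{Tho} with `de Rham and regular' as the only condition at $p$, and with oddness as a conclusion.

\begin{introcor}\label{corC}
If $F$ is totally real, then every $\rho$ as in Conjecture \ref{conjA} is totally odd and potentially modular.
\end{introcor}

Oddness was proved by Calegari \cite{Cal1,Cal2} under hypotheses on $p$ and $\ol\rho$. By \cite{BR}, the representation in Corollary \ref{corC} arises from geometry whenever some $k_\tau > 1$.

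Conjecture \ref{conjA} predicts that the symmetry of the weights is automatic. (For ordinary representations of imaginary quadratic fields with large residual image, see \cite{Cal1}.) We can prove a part of this.

\begin{introthm}\label{thmD}
Let $\rho$ be as in Conjecture \ref{conjA}. Suppose that for every $\tau$ we have $k_\tau \equiv k_{\tau c} \bmod 2$, and that $k_\tau = 1$ implies $k_{\tau c} = 1$. Then $k_\tau = k_{\tau c}$ for every $\tau$, and so $\rho$ is potentially modular.
\end{introthm}

We have not been able to exclude the remaining asymmetric weights, and we do not address descent from $F'$ to $F$.

The proof starts from the idea of \cite{Tho} that Hensel's lemma can replace the Taylor--Wiles hypothesis, provided that the constants involved do not change under base change. Thorne applies this to two representations which are $p$-adically close. We apply it to an approximate \emph{family} joining two representations which are merely congruent. This leads to Theorem \ref{thm_lifting}, a modularity theorem for $\GL_n$ over CM fields with no condition on the residual image. Its automorphic side uses the method of Calegari--Geraghty \cite{CG} at a point of characteristic $0$, as in \cite{AHTW2}, which follows \cite{Pan,NT23}. We replace the usual Taylor--Wiles level structure by one for which the patched complex is still perfect. An essential input is the theorem of A'Campo--Hevesi--Thorne--Whitmore \cite{AHTW} bounding torsion in the cohomology of unitary Shimura varieties.

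Theorem \ref{thm_lifting} asks that the two representations lie in a common family at each place. In \S\ref{sec_local} we build such families at $p$, using the Fargues--Fontaine curve. In \S\ref{sec_HBAV} we find an abelian variety congruent to $\rho$, following \cite{Tay,Tho}. After proving Theorem \ref{thm_lifting} in \S\S\ref{sec_LG}--\ref{sec_mod}, we match Hodge--Tate weights in \S\ref{sec_ded} by a variant of Harris's tensor product trick \cite{Har}.

\subsection{Notation}\label{notation}

A CM field $F$ is totally imaginary, and $F^+$ is its maximal totally real subfield. Frobenius elements are geometric, and the cyclotomic character $\epsilon$ has Hodge--Tate weight $-1$. We write $E \subset \Qpb$ for a finite extension of $\Q_p$, with integers $\cO$, uniformizer $\varpi$ and residue field $\F$. We enlarge $E$ when convenient. For rigid spaces, `connected' and `irreducible' are meant geometrically.

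We fix $\iota : \Qpb \cong \mathbb{C}$. A representation $G_F \to \GL_n(\Qpb)$ is \emph{modular} if it is isomorphic to $r_{\pi,\iota}$ for a cuspidal, regular algebraic automorphic representation $\pi$ of $\GL_n(\mathbb{A}_F)$. It is \emph{geometric} if it is finitely ramified and de Rham above $p$, \emph{regular} if its $\tau$-Hodge--Tate weights are distinct for each $\tau$, and \emph{strongly irreducible} if it is irreducible on every open subgroup. We write $\disc(g)$ for the discriminant of the characteristic polynomial of a matrix $g$.

Two standard facts are used without further comment. First, $F^+$ has soluble totally real extensions with prescribed Galois completions at finitely many finite places, linearly disjoint from any given finite extension \cite[Lemma 4.1.2]{CHT}. Second, a topologically finitely generated, virtually pro-$p$ group has open Frattini subgroup. A surjection from $G_F$ onto such a group therefore stays surjective over every extension linearly disjoint from a suitable finite one.

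\section{Local families}\label{sec_local}

Let $K/\Q_\ell$ be a finite extension. A family over an affinoid $Y$ is a continuous homomorphism $G_K \to \GL_n(\cO(Y))$.

\begin{definition}
Two representations $r, r' : G_K \to \GL_n(E)$ are \emph{linked} if, after enlarging $K$ and $E$, they are two fibres of a family over a reduced irreducible affinoid. When $\ell = p$, we require all fibres to be semistable with the same Hodge--Tate weights.
\end{definition}

\begin{lemma}\label{lem_affinoid}
Let $Z$ be a reduced irreducible rigid space which is an increasing admissible union of affinoids. Then any two points of $Z$ lie in the image of a normal irreducible affinoid.
\end{lemma}
\begin{proof}
The normalization of $Z$ is connected, and is an increasing union of affinoids $Z_j$. Lift the two points. The connected components of the $Z_j$ through the first point have open and closed union, so one of them contains the second.
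\end{proof}

Applying this to $\GL_n$ shows that being linked depends only on isomorphism classes.

From now on let $\ell = p$. Let $\approx$ be the equivalence relation on potentially semistable representations generated by the following: over a finite extension of $K$, the two representations are isomorphic to fibres of a semistable family over a connected affinoid, along which the Hodge--Tate weights and the Jordan type of the monodromy operator $N$ are constant. It is compatible with direct sums and with twisting.

\begin{lemma}\label{lem_chain}
If $r \approx r'$, then $r$ and $r'$ are linked.
\end{lemma}
\begin{proof}
Inserting families of conjugates, we get a chain of families whose endpoints agree as matrices. After enlarging $K$, they are all trivial modulo $p$. They then map to the generic fibre $\mathfrak{X}$ of a framed semistable deformation ring of the trivial representation. By \cite[\S3.3]{Kis}, $\mathfrak{X}$ is formally smooth over the stack of filtered $(\varphi,N)$-modules. The stratum of this stack with a given Jordan type is smooth, because for fixed $N$ the possible $\varphi$ form a torsor under the centralizer of $N$. So the corresponding stratum of $\mathfrak{X}$ is smooth, and the chain lies in one of its irreducible components. Apply Lemma \ref{lem_affinoid} to the Zariski closure of that component.
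\end{proof}

We normalize slopes so that $\epsilon$ has slope $-1$. The slope of a de Rham character is then the mean of its Hodge--Tate weights. If $r$ is semistable, decompose $\mathrm{WD}(r)^{F\text{-ss}}$ into indecomposables, and record the dimension and the mean slope of each. We call these pairs the \emph{strings} of $r$.

\begin{theorem}\label{thm_local}
\begin{enumerate}
\item Let $r, r'$ be semistable, with the same Hodge--Tate weights and the same strings. Then $r \approx r'$.
\item Let $r$ be crystalline and regular of dimension $2$, and let $k$ be the mean of the differences $k_\tau$. Suppose that $r$ has slopes $\mu \pm s$ with $0 < s < k/2$. Then for each rational $s' \in (0,k/2)$ there is a crystalline representation $r'$ of an open subgroup of $G_K$, with slopes $\mu \pm s'$, such that $r \approx r'$.
\end{enumerate}
\end{theorem}

\subsection{Flags on the Fargues--Fontaine curve}

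Let $X$ be the curve of \cite{FF} attached to $\mathbb{C}_p^\flat$ and $E$. It is a Dedekind scheme with Picard group $\Z$, with $H^0(X,\cO_X) = E$, and with $H^1(X,L) = 0$ for $\deg L \geq 0$. The residue field $k(w)$ of a closed point is an untilt of $\mathbb{C}_p^\flat$, so it has the same value group and residue field as $\Qpb$.

For an $E$-affinoid algebra $A$, we use vector bundles on $X_A$ in the following concrete sense. Let $\mathbf{B}$ be the ring of a fundamental annulus for $\varphi$ with the point $\infty$ in its interior. Let $\mathbf{B}'$ be the ring of the boundary circle for which both restriction and $\varphi$ map $\mathbf{B}$ to $\mathbf{B}'$. A bundle is a $\varphi$-module over the pair $\mathbf{B}_A = \mathbf{B} \hot_{\Q_p} A$, $\mathbf{B}'_A = \mathbf{B}' \hot_{\Q_p} A$, and its cohomology is that of $\varphi - 1$. Since $\hot_E A$ preserves exact sequences of Banach spaces, $H^0(X_A,\cO_X) = A$ and $H^1(X_A,L) = 0$ for $L$ as above.

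Given line bundles $L_1,\dots,L_n$, a \emph{flag of type $L_\bullet$} over $A$ is a trivializable bundle on $X_A$ with a full flag of subbundles $F_i$ and isomorphisms $F_i/F_{i-1} \cong L_i$. The coordinates in the next proof imitate those of \cite{FKMM} on spaces of maps from $\mathbb{P}^1$ to a flag variety.

\begin{proposition}\label{prop_flags}
Let $L_1,\dots,L_n$ be line bundles on $X$. Any two flags of type $L_\bullet$ over $E$ are joined, through $E$-points, by a chain of flags over connected affinoids.
\end{proposition}
\begin{proof}
Choose a trivialization. The Pl\"ucker coordinates of $F_i$ are sections of $M_i = (L_1 \otimes \dots \otimes L_i)^{-1}$. Let $Q_i$ and $Q_i^+$ be those indexed by $\{1,\dots,i\}$ and $\{1,\dots,i-1,i+1\}$. Scaling the last coordinate, we may assume that $Q_n$ is a fixed generator of $M_n$.

\emph{Step 1. For a suitable trivialization, the $Q_i$ are non-zero and have pairwise disjoint zeros.} Choose it first so that all $Q_i \neq 0$. Let $v_w \in S_n$ be the relative position, at a closed point $w$, of $F_\bullet$ and the opposite coordinate flag, with $v_w = 1$ meaning transversal. Then $v_w = 1$ for almost all $w$, and $Q_i(w) = 0$ if and only if the simple reflection $s_i$ occurs in $v_w$. Make the change of basis which replaces $Q_i$ by $Q_i + aQ_i^+$. For all but finitely many $a \in E$, each non-trivial $v_w$ is replaced by the shorter of $v_w$ and $s_iv_w$, and each trivial one by $1$ or $s_i$. We can thus decrease $\sum_w \max(\ell(v_w)-1,0)$ until it vanishes.

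\emph{Step 2. Fix such $Q_i$. Any generators $\xi_i$ of the modules $M_i|_{\operatorname{div} Q_i} \hot A$ are the restrictions of the $Q_i^+$ for some flag over $A$ with these $Q_i$. When $A = E$, this flag is unique up to isomorphism.} Write $x_i$ for the lower simple root subgroups. A flag with the given $Q_i$ is obtained from the standard flag by a meromorphic lower unipotent matrix $g$. This matrix is regular away from the zeros of the $Q_i$. Near a zero of $Q_i$, all $F_j$ with $j \neq i$ are transversal to the opposite flag, so $Q_i^+$ is a unit and $g\,x_i(-Q_i^+/Q_i)$ is regular.

Conversely, suppose that $g$ is regular away from the zeros and that $g\,x_i(-\xi_i/Q_i)$ is regular near those of $Q_i$. Then the vectors $Q_j \cdot g(e_1 \wedge \dots \wedge e_j)$ are regular and nowhere zero, so they define a flag with the required coordinates. We can solve for the entries of $g$ in order of their distance from the diagonal. Each step prescribes the principal parts of one function, and has a solution since $H^1(X_A,\cO_X) = 0$. If $g, g'$ are two solutions, then $g'g^{-1}$ is regular, hence constant.

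\emph{Step 3. Two flags over $E$ with the same $Q_i$ lie in a common family.} Interpolate their data by $(1-s)\xi_i + s\xi_i'$. At a zero $w$ of $Q_i$ this vanishes for at most one value $s_w \in k(w) - \{0,1\}$. By the description of $k(w)$, there is $\lambda_w \in \Qpb$ with $|s_w - \lambda_w| < \min(|\lambda_w|,|\lambda_w-1|)$. Remove from the closed unit disc the open discs of this radius about the conjugates of $\lambda_w$, for every $w$. What remains is a connected affinoid containing $0$ and $1$, over which Step 2 applies.

\emph{Step 4.} Let $Q_i'$ be a non-zero section of $M_i$ whose zeros avoid those of all the $Q_j$. By Steps 2 and 3, our flag is joined to one with $Q_i^+ \equiv Q_i' \bmod Q_i$, that is, $Q_i^+ = Q_i' + aQ_i$ with $a \in E$. A change of the coordinates $i, i+1$ by an element of $\SL_2(E)$ now replaces $Q_i$ by $Q_i'$ and fixes the other $Q_j$. Every effective divisor of degree $\deg M_i$ is the divisor of a section. Given two flags, we can therefore move both, one index at a time, to flags with the same $Q_i$. Step 3 finishes the proof.
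\end{proof}

\subsection{Proof of Theorem \ref{thm_local}}

Let $D = \oplus_{i=1}^n D_i$ be a $(\varphi,N)$-module over $K_0 \otimes A$, where the $D_i$ are free $\varphi$-modules of rank $1$ and $ND_i \subset \oplus_{j<i}D_j$. Let $\cE(D) \cong \oplus_i \cE(D_i)$ be the associated $G_K$-equivariant bundle \cite[Ch.~10]{FF}. Its completion at $\infty$ is $D_K \hot_K \BdR$, compatibly with the evident flags.

Fix weights $h_{\tau,1} \leq \dots \leq h_{\tau,n}$ and an integer $m$ exceeding their differences. Let $\mathsf{U}$ be the upper unipotent group. For $u \in \mathsf{U}(\BdR/t^m \hot A)$, let $\cV(u)$ be the modification of $\cE(D)$ at $\infty$ with lattice $u\,t^{-h}(D_K \hot_K \BdR)$. It has a flag whose graded pieces $L_i$ do not depend on $u$. Call $u$ \emph{good} if $\cV(u)$ is trivial, and \emph{algebraic} if $u \in \mathsf{U}(K' \otimes A)$ for a finite extension $K'/K$. We use three facts.

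(a) If $u$ is good and algebraic, then $H^0(\cV(u))$ is a family of semistable representations of $G_{K'}$ with weights $h$ and $(\varphi,N)$-module $D$. For $A = E$, every semistable representation with module $D$ whose Hodge filtration is in general position with respect to the flag arises in this way. Fibre by fibre, this is the dictionary of \cite[Ch.~10]{FF}.

(b) The algebraic elements are dense, and the good elements form an open set. The first claim holds because $\ol K$ is dense in $\BdR$ \cite{Col}. For the second, if $u'$ is near a good element $u$, lift $u'u^{-1}$ to a matrix over $\mathbf{B}_A$ near $1$. Then $\cV(u')$ has a Frobenius matrix near $1$. Such a matrix can be trivialized by successive approximation, as $\varphi - 1 : \mathbf{B}_A \to \mathbf{B}'_A$ is an open surjection.

(c) If $H^1(X_A, \cE(D_i) \otimes \cE(D_j)^{-1}) = 0$ for $i < j$, then every flag of type $L_\bullet$ over $A$ is isomorphic to some $\cV(u)$. Indeed, its modification with lattice $\sum_i t^{h_i}F_i$ has graded pieces $\cE(D_i)$, so it splits and is isomorphic to $\cE(D)$. Since the weights increase, this construction applied to $\cV(u)$ gives back $\cE(D)$ itself.

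\begin{proof}[Proof of (1)]
By the smoothness used in Lemma \ref{lem_chain}, we may move $\varphi$ and the filtration in a small polydisc, keeping $N$ and the strings fixed. So we may assume that the modules $D, D'$ of $r, r'$ have the above form, with slopes in increasing order, and that both filtrations are in general position.

Suppose first that $D = D'$. Then (c) applies to $D \otimes_E A$ for every $A$. Let $u$ be good over $E$. Applying (b) over the unit disc, the segment between two algebraic elements close to $u$ is good. All algebraic elements close to $u$ thus give one $\approx$-class, which we call $[u]$. If $u$ is good over a connected affinoid, then approximating it by an algebraic element shows that $[u(y)]$ is the same at all $E$-points $y$.

If $\cV(u) \cong \cV(u')$ as flags, then by the last sentence of (c) we have $u' = fug$. Here $f$ is an automorphism of $\cE(D)$ which is the identity on graded pieces, and $g \in \mathsf{U}$ preserves the lattice $t^{-h}(D_K \otimes_K \BdR)$. Joining $f$ and $g$ linearly to the identity shows that $[u] = [u']$. So $[u]$ depends only on the flag. By Proposition \ref{prop_flags} and (c) it is constant, and $r \approx r'$.

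In general $D_i'$ is obtained from $D_i$ by multiplying $\varphi$ by a unit $\lambda_i$, constant along each string. After an unramified extension of $K$ we can take $\lambda_i \equiv 1 \bmod \varpi$. The multipliers $1 + s(\lambda_i - 1)$ define a module over $A = E\langle s\rangle$, which becomes constant over $W(\ol\F_p) \hot A$. It therefore has a good element, hence a good algebraic one. This gives a family whose fibres at $0$ and $1$ have modules $D$ and $D'$, and we are reduced to the first case.
\end{proof}

\begin{proof}[Proof of (2)]
Multiply $\varphi$ on $D_1$ and $D_2$ by $T$ and $T^{-1}$, where $T$ is the coordinate on the closed annulus over which the slopes move from $\mu \pm s$ to $\mu \pm s'$. Let $A$ be the ring of this annulus. By (1) and (b), it is enough to find a good element over $A$.

The hypothesis of (c) asks that $\varphi - b : \mathbf{B}_A \to \mathbf{B}'_A$ be surjective, for a certain topologically nilpotent $b \in A^\times$. An element of the target is a convergent sum of terms $[z] \otimes f$. Such a term is the image of $-\sum_{j \geq 0} b^{-j-1}[z^{p^j}]f$ if $|z| \leq |p^\flat|$, and of $\sum_{j \geq 1} b^{j-1}[z^{1/p^j}]f$ otherwise. In each case the norm grows by a bounded factor. So (c) applies.

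It remains to construct one flag of type $(L_1,L_2)$. We have $L_2 \cong L_1^{-1}$. After enlarging $E$, the sections of $L_1^{-1}$ are the solutions of $\varphi(x) = ax$, where $a \in A^\times$ is a constant multiple of $T$. It is topologically nilpotent because $s, s' < k/2$. As in \cite[\S6.2]{KL}, each $z$ with $0 < |z| < 1$ gives a solution $x_z = \sum_{j \in \Z} a^{-j}[z^{p^j}]$. At a rank one point, this series has a unique largest term unless $|a| = |[z]|^{(p-1)p^j}$ for some $j$. This cannot happen for both $z$ and $z^{p+1}$. So $x_z$ and $x_{z^{p+1}}$ have no common zero, and they embed $L_1$ as a subbundle of the trivial bundle of rank $2$.
\end{proof}

\section{HBAVs}\label{sec_HBAV}

We use polarised Hilbert--Blumenthal abelian varieties (HBAVs) as in \cite{Rap} and \cite[\S3]{Tho}. We also need the following theorem of Moret-Bailly; see \cite{Mor} and, for the last sentence, \cite[Theorem 3.3]{Tho}.

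\begin{theorem}\label{thm_MB}
Let $X$ be a smooth, geometrically connected, quasi-projective variety over a number field $K$. Let $S$ be a finite set of places including the infinite ones, and let $\Omega_v \subset X(K_v)$ be non-empty open sets for $v \in S$. Then $X$ has a point over an $S$-split finite extension of $K$ which lies in $\Omega_v$ at every place above each $v \in S$. If $X$ is the generic fibre of a flat surjective $\cO_{K,S}$-scheme of finite type, and has a projective compactification with boundary of codimension at least $2$, then the point can be chosen $S$-integral.
\end{theorem}

\begin{proposition}\label{prop_HBAV}
Let $F$ be a CM field, and let $\ol\rho : G_F \to \GL_2(\F)$ be continuous of determinant $\ol\epsilon^{-1}$. Let $\Sigma, \Sigma'$ be disjoint finite sets of finite places, with $\Sigma'$ lying above $p$. Then there is an HBAV $A$ over a CM extension $F'/F$, and a rank $2$ factor $\rho_A : G_{F'} \to \GL_2(\cO)$ of its first \'etale cohomology, such that:
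\begin{enumerate}
\item $\rho_A$ lifts $\ol\rho|_{G_{F'}}$ and is strongly irreducible.
\item $A$ has purely toric reduction above $\Sigma$, and good reduction elsewhere.
\item The reduction is supersingular above $\Sigma'$, and ordinary at the $p$-adic places not above $\Sigma \cup \Sigma'$.
\item Over any CM extension of $F'$, $\rho_A$ becomes modular over a further CM extension, which can be chosen linearly disjoint from any given finite one.
\end{enumerate}
\end{proposition}
\begin{proof}
Choose a totally real field $M \neq \Q$ in which $p$ is inert, with residue field containing $\F$, and an odd prime $\ell \neq p$. Let $S \supset \Sigma$ be a finite $c$-stable set of finite places. We ask that it contain those dividing $p\ell$ and the discriminants of $F$ and $M$, those where $\ol\rho$ ramifies, and two further places $u_1, u_2$. For each $v \in S$ choose an elliptic curve $C_v$ over $\ol F_v$ with the reduction type required in (2) and (3). At $u_i$ we ask for ordinary reduction, with endomorphism fields $k_i$ such that $Mk_1 \neq Mk_2$. After a CM extension of $F$, each $C_v$ is defined and semistable over $F_v$, and $G_{F_v}$ acts trivially on $C_v[p\ell]$ and $\ol\rho$.

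Let $Y/\cO_{F,S}$ classify polarised $M$-HBAVs with symplectic isomorphisms $A[p] \cong \ol\rho^\vee \otimes_\F \cO_M/(p)$ and $A[\ell] \cong (\Z/\ell \oplus \mu_\ell) \otimes \cO_M$. It is smooth and surjective over $\cO_{F,S}$, its generic fibre is geometrically connected, and the boundary of its minimal compactification has codimension $[M:\Q]$ (see \cite{Rap} and \cite[\S3]{Tho}). The variety $C_v \otimes \cO_M$ gives a point of $Y(F_v)$, and nearby points have the same reduction. Apply Theorem \ref{thm_MB} to $\Res_{F/F^+}Y$, with these neighbourhoods and with all real points at the infinite places. We get $F'$ and $A$ satisfying (2), (3) and the first part of (1).

If $\rho_A$ were not strongly irreducible, Faltings's theorem would make $\End^0_M(A_{\ol F})$ larger than $M$. This algebra embeds in both $Mk_1$ and $Mk_2$, which is impossible. Finally, (4) is \cite[Theorem 7.1.11]{ACC}, which proves this form of potential modularity for strongly irreducible rank $2$ compatible systems with weights $\{0,1\}$.
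\end{proof}

\section{Local-global compatibility}\label{sec_LG}

Let $n \geq 2$, and let $F$ be a CM field satisfying:
\begin{itemize}
\item[(H)] $F$ contains an imaginary quadratic field $F_0$ and a real abelian field $F_1$, with $p$ split completely in both, and $[F_1:\Q] > n^2[F_v:\Q_p]$ for all $v | p$.
\end{itemize}
Let $S$ be the set of places above a finite set of primes, which includes $p$ and the primes ramified in $F$. Let $\ol R : G_{F,S} \to \GL_n(\F)$ be continuous. Fix a finite Galois extension $M/F^+$, unramified outside $S$ and containing $F(\zeta_p)$, over which $\ol R$ is trivial.

\subsection{Patched Galois groups}

A \emph{Taylor--Wiles sequence} is a sequence of sets $Q_N = \{v_{N,1},\dots,v_{N,q}\}$ of degree one places outside $S$, whose residue characteristics are distinct and congruent to $1$ modulo $p^{2N}$. Choose a Frobenius lift $\Phi_{N,i}$ and a generator $t_{N,i}$ of tame inertia at $v_{N,i}$.

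We patch Galois groups, as is also done in \cite{DT}. Let $G_N$ be the Galois group over $F$ of the maximal pro-$p$ extension of $M$ unramified outside $S \cup Q_N \cup Q_N^c$, and let $\Gamma_N$ be its quotient unramified at $Q_N^c$. By class field theory these groups have a bounded number of generators. Let $G_N(j)$ be the Frattini series of the subgroup fixing $M$. After passing to a subsequence, there is a finitely generated, virtually pro-$p$ group $G_\infty$ with compatible isomorphisms $G_\infty/G_\infty(j) \cong G_N/G_N(j)$ for $N \geq j$. We can arrange that they respect the action of $c$, the maps from $G_{F_v}$ for $v \in S$, and the maps to the quotient unramified outside $S$. We can also arrange that $\Phi_{N,i}, t_{N,i}$ correspond to fixed elements $\Phi_i, t_i$, which commute. The limit of the $\Gamma_N$ is the quotient $\Gamma_\infty$ of $G_\infty$ by the closed normal subgroup generated by the $t_i^c$.

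\subsection{Limits of Hecke eigenvalues}

Let $\wt G = U(n,n)$ over $F^+$, and let $P$ be its Siegel parabolic, with Levi $\Res_{F/F^+}\GL_n$ and unipotent radical $\mathsf{N}$. Put $d = n^2[F^+:\Q]$. The locally symmetric spaces $X_U$ of $\GL_{n/F}$ and $\wt X$ of $\wt G$, defined as in \cite[\S2]{ACC}, have dimensions $d-1$ and $2d$. Write $\partial$ for the Borel--Serre boundary of $\wt X$ and $\partial_P$ for its Siegel stratum. Fix an integral model $\wt V$ of an irreducible algebraic representation of $\Res_{F^+/\Q}\wt G$ over $\cO$, factorized over the $p$-adic embeddings, and put $V = \wt V^{\mathsf{N}}$. Let $U$ be a neat principal congruence subgroup of $\GL_n(\widehat\cO_F)$, of level an integer supported on $S$. Let $U_N \subset U$ consist of the elements trivial modulo each place of $Q_N \cup Q_N^c$.

For $w \notin S$ and $\sigma \in W_{F_w}$ there is a polynomial $P_{w,\sigma}$, with coefficients in the centre of the category of smooth $\cO[\GL_n(F_w)]$-modules, which interpolates the characteristic polynomial of $\sigma$ under the Tate-normalized local Langlands correspondence. These polynomials are compatible with parabolic induction (\cite{HM}, \cite[\S IX.7]{FS}). Let $\T$ be the polynomial $\cO$-algebra on all their coefficients. Define $\wt\T$ and $\wt P_{w,\sigma}$ similarly for $\wt G$, using only primes split in $F_0$. The constant term $\wt\T \to \T$ corresponds to the operation $R \mapsto \wt R = R \oplus R^{c,\vee}\epsilon^{1-2n}$.

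Fix a non-principal ultrafilter on $\mathbb{N}$, along which all limits are taken. A \emph{limit eigensystem} is a homomorphism $x : \T^{\mathbb{N}} \to \cO'$, with $\cO'$ the integers of a finite extension of $E$, which modulo each $p^m$ is the limit of a sequence of $\cO$-algebra homomorphisms $\T \to \cO'/p^m$. Write $\wt x$ for its pullback to $\wt\T^{\mathbb{N}}$. We say that $x$ \emph{occurs} in a sequence of $\T$-modules $M_N$ if $x((a_N)) = 0$ whenever $a_NM_N = 0$ for all $N$. This notion has the following properties.

(O1) If the $M_N$ have filtrations of bounded length, then $x$ occurs in $M_N$ if and only if it occurs in a graded piece. This holds because $\ker x$ is prime.

(O2) If $x$ occurs in finitely generated $\cO$-modules $M_N$, then it occurs in $M_N/p^{m_N}$ for $m_N$ large enough. This is the Artin--Rees lemma.

(O3) Suppose that $x$ occurs in $H^*(X_{U_N},V/p^N)$ and reduces to the eigensystem of $\ol R$. Then there is a continuous semisimple $R_x : G_\infty \to \GL_n(\Qpb)$ such that, for places $w_N \notin S \cup Q_N \cup Q_N^c$, the characteristic polynomial of $R_x(\lim \Frob_{w_N})$ is $x((P_{w_N,\Frob}))$. Indeed, Scholze constructs Galois determinants over these Hecke algebras modulo ideals of bounded nilpotence degree (\cite[\S5.4]{Sch}, unconditional here as in \cite[\S2.3]{ACC}), and $x$ kills those ideals. Modulo $p^m$ the resulting determinants factor through $G_N/G_N(j)$ with $j$ independent of $N$ \cite[Proposition 3.7, Lemma 3.8]{Che}. So they have a limit.

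(O4) If moreover $R_x$ is irreducible, then $\wt x$ does not occur in the cohomology of the strata of $\partial - \partial_P$, or in the boundary cohomology of $\GL_n$. Here we allow any neat levels maximal outside $S \cup Q_N \cup Q_N^c$, any $p$-adic coefficients, and either support condition. Indeed, up to filtrations of bounded length, $\wt\T$ acts on these groups through the cohomology of a Levi subgroup with a factor $\GL_m$, $0 < m < n$ (\cite[\S\S3--4]{NT16}, \cite[\S2.4]{ACC}). Over the Hecke algebra of that Levi, modulo an ideal of bounded nilpotence degree, Scholze's determinant has a factor of degree $m$. Take the product over $N$. The coefficients of the factors are integral over the image of $\wt\T^{\mathbb{N}}$, so if $\wt x$ occurred it would extend to them. Then $\wt R_x$ would have a summand of dimension $m$, whereas its two irreducible summands have dimension $n$.

Fix a prime $\ell_0$, not below $S$, which splits completely in $F$. In terms of Satake parameters let $\Delta = \prod_{w | \ell_0}\prod_{i \neq j}(X_{w,i}/X_{w,j} - \ell_0) \in \wt\T$.

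\begin{theorem}[{\cite[\S\S1.2, 2.2]{AHTW}}]\label{thm_AHTW}
There is an integer $e$ such that $(p\Delta)^e$ kills $H^i(\wt X,\mathcal{W})$ for $i < d$ and $H^i_c(\wt X,\mathcal{W})$ for $i > d$, for all neat product levels hyperspecial at $\ell_0$ and all finite $\cO$-modules $\mathcal{W}$ with an action of the level at $p$.
\end{theorem}

(The reference treats constant coefficients. The general case follows from the Hochschild--Serre spectral sequence and Poincar\'e duality.) The next proof is a version of the degree-shifting arguments of \cite{ACC,CN,AHTW}.

\begin{theorem}\label{thm_LG}
Let $x$ be as in (O3). Suppose that $R_x$ is irreducible and that $\wt x(\Delta) \neq 0$. Then:
\begin{enumerate}
\item For each $v | p$, $R_x|_{G_{F_v}}$ is de Rham, with Hodge--Tate weights in an interval depending only on $V$.
\item For $a, b \in \Z$, the characteristic polynomial of $\wt R_x(\Phi_i^at_i^b)$ is the image under $\wt x$ of the sequence $\wt P_{v_{N,i},\Phi_{N,i}^at_{N,i}^b}$.
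\end{enumerate}
\end{theorem}
\begin{proof}
Fix $v | p$, lying above the place $\bar v$ of $F^+$, and put $d_v = [F_v:\Q_p]$.

\emph{Step 1.} Choose $\wt V'$ agreeing with $\wt V$ at $\bar v$, such that at some embedding not above $\bar v$ the entries of its infinitesimal character have pairwise distinct differences. Put $V' = (\wt V')^{\mathsf{N}}$. Shrink $U_N$ at the $p$-adic places not above $\bar v$ until $V/p^N$ and $V'/p^N$ are both sums of copies of their common factor at $\bar v$. By the Hochschild--Serre sequence and (O1), $x$ occurs in $H^i(X_{U_N},V')$ for some $i < d$. This group embeds, by pullback, in $H^i(\partial_P,\wt V')$ at the corresponding principal level (compare \cite[Theorem 2.4.4]{ACC}). So $\wt x$ occurs there.

\emph{Step 2.} Let $U'$ be the level of $\wt G$ at the $p$-adic places other than $\bar v$. We claim that $\wt x$ occurs in $H^d(\partial_P,\wt V' \otimes W_N)$ for some finite free $\cO$-modules $W_N$ with a smooth action of $U'$.

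First we show that for any such $W$,
\begin{equation}\label{eq_van}
H^i(\partial_P,\wt V' \otimes W \otimes \cO[[U']]) = 0 \quad \text{for } i < d.
\end{equation}
The components of $\partial_P$ are classifying spaces of arithmetic groups $\Gamma \subset P(F^+)$. We may reduce modulo $\varpi$, and replace $\Gamma$ by a normal subgroup. So we may assume that $\Gamma$ acts trivially on $\wt V' \otimes W/\varpi$, and is an extension of a finite index subgroup of the central units $\cO_F^\times$ by a lattice $\Gamma_0 \subset \mathsf{N}(F^+)$. Let $H \supset H_0$ be the closures of $\Gamma \supset \Gamma_0$ in $U'$. It suffices to treat the coefficients $\F[[H]]$.

We have $\dim H_0 = d - n^2d_v$. By (H) and Leopoldt's conjecture for $F_1$ \cite{Bru}, $\dim H/H_0 \geq n^2d_v$. (Omitting one place does not lower the rank, as units have norm $\pm1$.) The Koszul complex shows that $H^b(\Gamma_0,\F[[H]])$ vanishes for $b < \dim H_0$, and is always the tensor product of a finite $\Gamma/\Gamma_0$-module with $\F[[H/H_0]]$. In the same way, the cohomology of $\Gamma/\Gamma_0$ with such coefficients vanishes in degrees below $\dim H/H_0$. This proves \eqref{eq_van}.

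Now suppose that $\wt x$ occurs in $M_N = H^i(\partial_P,\wt V' \otimes W_N)$, with $i < d$. For an open normal subgroup $U'' \subset U'$, let $W_N'$ be the kernel of the augmentation $W_N \otimes \cO[U'/U''] \to W_N$. By \eqref{eq_van} and compactness, the image of the augmentation in $M_N$ lies in any given $p^mM_N$ once $U''$ is small. Then $M_N/p^m$ is a subquotient of $H^{i+1}(\partial_P,\wt V' \otimes W_N')$. By (O2), the claim follows by induction.

\emph{Step 3.} Put $\mathcal{W}_N = \wt V' \otimes W_N$. By (O4), $\wt x$ occurs in $H^d(\partial,\mathcal{W}_N)$. By Theorem \ref{thm_AHTW} it does not occur in $H^{d+1}_c(\wt X,\mathcal{W}_N)$. Nor does it occur in the torsion of $H^d(\wt X,\mathcal{W}_N)$, which is a quotient of $H^{d-1}(\wt X,\mathcal{W}_N/p^m)$ for large $m$. So it occurs in $H^d(\wt X,\mathcal{W}_N)[1/p]$.

By Kostant's theorem, the rational cohomology of $\partial_P$ is built from that of $\GL_n$, in weights obtained by dividing the infinitesimal character of $\wt V'$ into two sets of size $n$. At our chosen embedding, these two sets are never translates of each other. So none of these weights is conjugate self-dual up to twist, and the interior cohomology of $\GL_n$ vanishes for each of them. By (O4), $\wt x$ does not occur in $H^d(\partial,\mathcal{W}_N)[1/p]$. It therefore occurs in the rational interior cohomology of $\wt X$.

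\emph{Step 4.} This last space is a semisimple Hecke module, accounted for by discrete cohomological automorphic representations of $\wt G$. These have Galois representations satisfying semisimplified local-global compatibility at all primes split in $F_0$ (\cite{Shi}; see \cite[Theorem 2.3.3]{ACC}). Passing to the limit gives (2).

The weight and level at $\bar v$ are fixed. So these Galois representations are semistable over one finite extension of $F_v$, with weights in one interval. Let $I_N \subset \cO'[G_F]$ be the annihilator of those which appear at stage $N$. Fix $m$. For a suitable large $N$, we can view $\wt R_x \bmod p^m$ as a representation of $G_F$, and its trace factors through the Hecke algebra at stage $N$. Hence $\tr \wt R_x(ab) \equiv 0 \bmod p^m$ for $a \in I_N$ and all $b$. The trace form on the algebra generated by the semisimple representation $\wt R_x$ is non-degenerate. So $I_N$ kills $\wt R_x \bmod p^{m-m_0}$, with $m_0$ independent of $m$. This reduction is therefore a quotient of a sum of copies of the potentially semistable lattice $\cO'[G_F]/I_N$. A lattice all of whose reductions are subquotients of semistable lattices with weights in a fixed interval is itself semistable, with weights in that interval \cite{Liu}. This proves (1).
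\end{proof}

\section{Modularity}\label{sec_mod}

Call $R : G_F \to \GL_n(\cO)$ \emph{big} if $R|_{G_{F(\zeta_{p^\infty})}}$ is irreducible over $\Qpb$, and the elements on which $R$ has distinct eigenvalues are dense in $G_{F(\zeta_{p^\infty})}$.

\begin{theorem}\label{thm_lifting}
Let $F$ be a CM field, let $n \geq 2$, and let $R_0, R_1 : G_F \to \GL_n(\cO)$ be big geometric representations such that:
\begin{enumerate}
\item $R_0 \equiv R_1 \bmod \varpi$.
\item $R_0|_{G_{F_v}}$ and $R_1|_{G_{F_v}}$ are linked for every finite place $v$.
\item $R_1$ is regular, and its Weil--Deligne representations at all finite places are pure of one weight.
\item Over any CM extension of $F$ which preserves the image of $R_1$, it becomes modular over a further CM extension, which can be chosen linearly disjoint from any given finite one.
\end{enumerate}
Then $R_0|_{G_{F'}}$ is modular for some CM extension $F'/F$ with $R_0(G_{F'}) = R_0(G_F)$.
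\end{theorem}

The proof occupies the rest of this section. Let $\ol\cG$ be the image of $R_0 \times R_1 \times \epsilon$. Every extension of $F$ that we make will preserve this image.

\subsection{An approximate family}

Let $S$ be a finite set containing the $p$-adic and ramified places. For $\gamma \in G_F$ put $\underline R(\gamma) = (1-s)R_0(\gamma) + sR_1(\gamma) \in \GL_n(\cO\langle s\rangle)$. Let $Y$ be the product of the unit disc, with coordinate $s$, and of the bases of the families $r_v$ given by (2) for $v \in S$. It has points $y_0, y_1$ with $s(y_i) = i$, at which the $r_v$ specialize to $R_0, R_1$. After a CM extension of $F$, each $r_v$ is defined on all of $G_{F_v}$ and is trivial modulo $p$. (At the conjugate of a place by $\gamma$, use the conjugate of $r_v$ by $\underline R(\gamma)$.)

By bigness, there are $\gamma_1,\dots,\gamma_a \in G_{F(\zeta_{p^\infty})}$ such that, for $i = 0,1$, the $R_i(\gamma_j)$ have distinct eigenvalues and span $M_n(E)$. Put $g_j = \underline R(\gamma_j)$. The $g_j$ have the same two properties outside a hypersurface of $Y$ which avoids $y_0$ and $y_1$. By Lemma \ref{lem_affinoid}, we may replace $Y$ by a normal irreducible affinoid on which they hold everywhere. Let $B = \cO(Y)^\circ$. The map $(y_0,y_1) : B \to \cO \times \cO$ is surjective; let $J$ be its kernel.

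There is also $\gamma_0 \in G_F$ such that $R_0(\gamma_0)$ and $R_1(\gamma_0)$ are scalar and $\epsilon(\gamma_0) \neq 1$. Otherwise $\epsilon$ would factor through the image of $G_F$ in $\PGL_n \times \PGL_n$, and give a non-zero invariant linear form on its Lie algebra. But that Lie algebra lies in the semisimple module $\ad^0R_0 \oplus \ad^0R_1$, which has no invariants.

Choose $C_0 \geq 1$ so that $p^{C_0}$ is divisible in $B$ by $\epsilon(\gamma_0) - 1$ and by each $\disc(g_j)$, and so that $p^{C_0}M_n(B) \subset \sum_j Bg_j$. Put $C = 3C_0$. These constants will not change when $F$ grows.

Let $\cG \subset \GL_n(B) \times \Z_p^\times$ be the closed subgroup generated by the images of the $r_v \times \epsilon$ and by finitely many elements $(\underline R(\gamma),\epsilon(\gamma))$. We include $\gamma_0,\dots,\gamma_a$, and enough other elements to make $\cG \to \ol\cG$ surjective. This group is topologically finitely generated, and its matrices are constant modulo $\varpi$. So it is profinite and virtually pro-$p$. Let $\cG'$ be its image in $\GL_n(B/p^{2C+1}J) \times \Z_p^\times$. The kernel $Z$ of $\cG' \to \ol\cG$ is finite.

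\begin{lemma}\label{lem_embedding}
After replacing $F$ by a CM extension, there is a continuous surjection $\theta : G_{F,S} \to \cG'$ lifting $R_0 \times R_1 \times \epsilon$, whose restriction at each $v \in S$ is conjugate to $r_v \times \epsilon$.
\end{lemma}
\begin{proof}
This is a standard use of Theorem \ref{thm_MB}; compare \cite[Proposition 3.2]{Cal2}. Write $\cG' = H \times_{H/Z} \ol\cG$ with $H$ finite. Let $X_0$ be the locus in the regular representation of $H$ where $H$ acts freely, and let $X$ be the twist of $X_0/Z$ by $G_F \to H/Z$. A point of $X$ over an extension $K/F$ gives a lift $G_K \to \cG'$. Every lift arises in this way, by Hilbert's Theorem 90. Over a local field, its conjugacy class is a locally constant function of the point.

We prescribe the given lifts at $S$. At finitely many other places, split over $F^+$, we prescribe unramified lifts whose Frobenius elements meet every conjugacy class of the Frattini quotient of $\cG'$. This is possible by the Chebotarev density theorem. Theorem \ref{thm_MB} for $\Res_{F/F^+}X$ gives a lift over a CM extension. It is surjective, since a proper subgroup of a finite group misses some conjugacy class. Its inertia groups outside $S$ are finite, and a further extension kills them.
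\end{proof}

Using (4) and soluble base change, we enlarge $F$ again, keeping $\theta$ surjective, so that $R_1$ is modular and (H) holds. Choose a prime $e > n^2$ not dividing $p(p-1)$ or the order of the residual image of $R_1$. Choose a character $\psi$ of $G_F$ of order $e$ which comes from $G_\Q$. Enlarge $S$ so that it is as in \S\ref{sec_LG}, and so that $\psi$ and the automorphic representation attached to $R_1$ are unramified outside it. At the new places, let $r_v$ be any unramified lift of $\theta$ to $\GL_n(B)$. We take the field $M$ of \S\ref{sec_LG} to trivialize $\psi$ as well.

\subsection{Taylor--Wiles places}

Put $l_0 = n[F^+:\Q] - 1$. The lifting argument below is close to the relative deformation theory of \cite{FKP}.

\begin{proposition}\label{prop_family}
There is a Taylor--Wiles sequence, of some size $q$, with the following properties.
\begin{enumerate}
\item There is a continuous $\mathbf{R} : \Gamma_\infty \to \GL_n(B)$ with fibres $R_0, R_1$ at $y_0, y_1$, whose restriction at each $v \in S$ is conjugate to $r_v$. All its fibres are absolutely irreducible, $\disc \mathbf{R}(\Phi_i)$ divides $p^{C_0}$, and $\mathbf{R}(t_i) \equiv 1 \bmod p^{C+1}$.
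\item The classes in $H^1(\Gamma_\infty,\ad R_1 \otimes E)$ which are de Rham above $p$ form a space of dimension $nq - l_0$.
\item $\psi R_1 \oplus (\psi R_1)^{c,\vee}$ has $2n$ distinct eigenvalues on each $\Phi_i$.
\end{enumerate}
\end{proposition}
\begin{proof}
\emph{Choice of places.} Let $W = M_n(J)/p^{C+1}$, with the adjoint action of $\theta$, and let $W^*$ be its Tate dual, a profinite module. Let $\Omega \subset G_{F,S}$ be the set of elements which $\theta$ maps to some $(g_j,1)$. Suppose that a cocycle $\phi : G_{F,S} \to W^*$ satisfies $\phi(\sigma) \in (\sigma-1)W^*$ for all $\sigma \in \Omega$. For $\tau \in \ker\theta$, comparing $\sigma$ and $\tau\sigma$ shows that $\phi(\tau)$ annihilates the $g_j$-invariants of $W$. These contain $Jg_j$, so $p^{C_0}\phi(\tau) = 0$. Thus $p^{C_0}\phi$ is inflated from $\cG'$. The central element given by $\gamma_0$ acts on $W^*$ by $\epsilon(\gamma_0)$, so $p^{C_0}$ kills $H^1(\cG',W^*)$. Hence $p^{2C_0}[\phi] = 0$.

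All cocycles with values in $W^*$ factor through one finite quotient of $G_{F,S}$. Since $W$ is a Noetherian $B$-module, closed submodules of the module of cocycles satisfy the descending chain condition. So there are $\sigma_1,\dots,\sigma_q \in \Omega$ such that
\begin{equation}\label{eq_dual}
p^{2C_0}\ker\Big(H^1(G_{F,S},W^*) \to \bigoplus_i W^*/(\sigma_i-1)\Big) = 0.
\end{equation}
By the same argument, we may assume that the corresponding kernel for $\ad R_1(1) \otimes E$ is zero.

These two conditions, and the congruence $\theta(\sigma_i) \equiv g_j \bmod p^{C+1}$, persist when the $\sigma_i$ move slightly in $\ker\epsilon$. By bigness we may thus assume that $R_1^{c,\vee}(\sigma_i)$ also has distinct eigenvalues. Everything so far factors through a group of order prime to $e$, so we can still choose $\psi(\sigma_i) \in \mu_e$ freely. As $e > n^2$, we can arrange (3) for the $\sigma_i$. By the Chebotarev density theorem, there is a Taylor--Wiles sequence with $\Phi_{N,i} \to \sigma_i$ in $G_{F,S}$.

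\emph{Proof of (1).} A \emph{solution of order $k$} is a representation of $\Gamma_\infty$ over $B/p^kJ$, congruent to $\theta$ modulo $p^{C+1}J$, together with matrices conjugating it to $r_v$ at each $v \in S$. Lemma \ref{lem_embedding} gives a solution of order $2C+1$. We show that a solution of order $k \geq 2C+1$ is congruent modulo $p^{k-C}J$ to one of order $k+1$. The limit is then the required $\mathbf{R}$, and its other properties follow from the congruence with $\theta$.

For $N$ large in terms of $k$, solutions of order at most $k+1$ are the same for $\Gamma_\infty$ and for $G_{F,S \cup Q_N}$, and we work with the latter group. Let $H^2_S$ be the second cohomology group of the mapping fibre of
\[ R\Gamma(G_{F,S \cup Q_N},W) \to \bigoplus_{v \in S}R\Gamma(F_v,W). \]
The obstruction to lifting our solution to order $k+C+1$ is a class $o \in H^2_S$. By functoriality, the obstruction to lifting its reduction of order $k-C$ to order $k+1$ is $p^Co$. We must show that $p^Co = 0$.

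Let $v \in Q_N$. Lift the images of Frobenius and tame inertia to $\Phi, t \in \GL_n(B)$, and write $\Phi t - t\Phi = p^kX$ with $X \in M_n(J)$. As $N$ is large, $H^2(F_v,W) = W/(\operatorname{Ad}\Phi - 1)W$, and the image of $o$ is the class of $\pm X\Phi^{-1}$. If $\alpha_i$ are the eigenvalues of $\Phi$, then $\ad\Phi$ satisfies the polynomial $T\prod_{i \neq j}(T - \alpha_i + \alpha_j)$. Applying this to $t$ gives $\disc(\Phi)X \in [\Phi,M_n(J)]$. So $p^{C_0}o$ is trivial at $Q_N$. By Poitou--Tate duality, applied to the finite submodules of $W$, the kernel of $H^2_S \to \oplus_{v \in Q_N}H^2(F_v,W)$ is dual to the kernel in \eqref{eq_dual}. Hence $p^{3C_0}o = 0$.

\emph{Proof of (2).} Put $W_m = \ad R_1/p^m$. For $N$ large in terms of $m$, we have $H^1(\Gamma_\infty,W_m) = H^1(G_{F,S \cup Q_N},W_m)$. The group of classes in $H^1(G_{F,S},W_m^*)$ which are trivial at $Q_N$ has order bounded independently of $m$, by the choice of the $\sigma_i$. Let $m \to \infty$ in the Poitou--Tate sequence and the Greenberg--Wiles formula. We find that $H^1(\Gamma_\infty,\ad R_1 \otimes E)$ surjects onto the sum of the local groups at $S$, and that the dimension in question is
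\[ 1 + nq - n^2[F^+:\Q] + \sum_{v | p}(h^1_{g,v} - h^0_v) + \sum_{v \in S,\, v \nmid p}h^2_v. \]
By purity, the last sum vanishes and $h^1_{g,v} = h^1_{f,v}$. By regularity, the middle sum is $n(n-1)[F^+:\Q]$. The total is $nq - l_0$.
\end{proof}

We now twist $R_0$, $R_1$ and $\mathbf{R}$ by $\psi$ and by a power of $\epsilon$. For a suitable large power, the cuspidal representation $\pi_1$ attached to $R_1$ contributes to $H^*(X_U,V)$, with $U$ and $V$ as in \S\ref{sec_LG}. By purity, $\Delta$ is then non-zero on $\wt R_1$. It suffices to prove that the new $R_0$ is modular.

\subsection{Patching}

The residual eigenvalues of Frobenius at $Q_N$ need not be distinct, so the cohomology at the usual Taylor--Wiles levels may have unbounded rank. We avoid this by dividing the diamond operators by the discriminant. (The comparison of levels in the proof is in the spirit of \cite[Proposition 3.1]{NT23}.)

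Let $v = v_{N,i}$, $G = \GL_n(F_v)$ and $\Lambda = \cO/p^N$. Put $\cA = \Lambda[\alpha_1^{\pm1},\dots,\alpha_n^{\pm1}]$, $\cH = \cA^{S_n}$, $\delta = \prod_{j \neq j'}(\alpha_j - \alpha_{j'})$ and $S_v = \Lambda[z_1,\dots,z_n]/(z_1^N,\dots,z_n^N)$. Define tame characters $\chi_j$ of $F_v^\times \cong W_{F_v}^{ab}$, with values in $\cA \otimes S_v$, by $\Phi_{N,i} \mapsto \alpha_j$ and $t_{N,i} \mapsto 1 + \delta z_j$.

Let $I_1$ be the pro-unipotent radical of the Iwahori subgroup $I$, let $T$ be the diagonal torus, and put $T_1 = T \cap I_1$. By Jacquet's lemma, applied to $C_c^\infty(G,\Lambda)$, the module $\cInd_{I_1}^G\Lambda$ is the universal tame principal series. In particular it is free over $\Lambda[T/T_1]$. Let $P_v$ be its base change along $(\chi_j) : \Lambda[T/T_1] \to \cA \otimes S_v$. The polynomial $P_{v,\sigma}$ acts on it as $\prod_j(X - \chi_j(\sigma))$.

\begin{lemma}\label{lem_TW}
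There is an $(\cA \otimes S_v)[G]$-submodule $L_v \subset P_v$ containing $\delta P_v$, flat over $S_v$, such that $L_v/(z) \cong \cInd_{\GL_n(\cO_{F_v})}^G\Lambda \otimes_\cH \cA$.
\end{lemma}
\begin{proof}
Since $q_v = 1$ in $\Lambda$, the endomorphism ring of $P' = \cInd_I^G\Lambda$ is $\cA \rtimes S_n$. The submodule $P_0 = \cInd_{\GL_n(\cO_{F_v})}^G\Lambda$ is the image of $\sum_{w \in S_n}w$. Let $(e_j)$ be a basis of $\cA$ over $\cH$, and let $e_j^* \in \cA$ be $\delta$ times the dual basis for the trace form. Consider the multiplication map $P_0 \otimes_\cH \cA \to P'$, and the map $m \mapsto \sum_j(\sum_w w)(e_j^*m) \otimes e_j$ in the other direction. Both composites are equal to $\delta$, which is not a zero-divisor on either module. So multiplication is injective, and its image $P''$ contains $\delta P'$.

A basis of $\cInd_{I_1}^G\Lambda$ over $\Lambda[T/T_1]$ identifies $P_v$ with $P' \otimes S_v$, and the two actions of $G$ agree modulo $\delta \cdot (z)$. Put $L_v = P'' \otimes S_v$. Since $\delta P_v \subset L_v$, this submodule is stable under $G$, and the two actions agree on $L_v/(z)$.
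\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_lifting}]
Let $\Pi_N$ be the complex of smooth $\prod_{v \in Q_N}\GL_n(F_v)$-modules which computes the cohomology of $V/p^N$ at level $U$ away from $Q_N$ and infinite level at $Q_N$. Define, using the Pontryagin dual,
\[ C_N = R\mathrm{Hom}\Big(\bigotimes_{v \in Q_N}L_v,\ \Pi_N\Big)^\vee. \]
This is a complex over $\otimes_vS_v$. By Lemma \ref{lem_TW}, its derived reduction modulo the variables $z_{ij}$ is $R\Gamma(X_U,V/p^N)^\vee \otimes_{\cH^{\otimes q}} \cA^{\otimes q}$. So $C_N$ is perfect, and the ranks of its minimal model do not depend on $N$. The limit is a perfect complex $C_\infty$ over $S_\infty = \cO[[z_{ij}]]$, a power series ring in $nq$ variables. Let $\T_\infty$ be the finite $S_\infty$-algebra of endomorphisms of $C_\infty$ generated by $\T^{\mathbb{N}}$ and the $\alpha_{ij}^{\pm1}$. Its $\Qpb$-points with $z = 0$ are the eigensystems in $H^*(X_U,V)[1/p]$, together with orderings of the roots of the limiting Hecke polynomials at the $v_{N,i}$. Let $x_1$ be such a point attached to $\pi_1$.

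By Franke's theorem and strong multiplicity one, the eigensystem of $\pi_1$ appears only in cuspidal cohomology, hence only in $l_0+1$ consecutive degrees (see the proof of \cite[Theorem 2.4.10]{ACC}). Complete $S_\infty[1/p]$ at $z = 0$, and apply \cite[Lemma 6.2]{CG} to the summand of $C_\infty$ belonging to $x_1$. We find an integral quotient $\T'$ of $\T_\infty$, through which $x_1$ factors, with $\dim \T'[1/p] \geq nq - l_0$.

Let $x$ be a $\Qpb$-point of $\T'$ at which all the discriminants $\delta_i$ are non-zero. This holds at $x_1$, so such points are Zariski dense. We claim that $x$ occurs in $H^*(X_{U_N},V/p^N)$. Suppose that $a_N \in \T$ kills this group. Then a bounded power of $a_N$ kills the cohomology at level $I_1$. By the spectral sequence for base change along the $\chi_j$, a bounded power kills the cohomology of $R\mathrm{Hom}(\otimes_vP_v,\Pi_N)$. Multiplication by $\prod_i\delta_i$ on $\otimes_vL_v$ factors through $\otimes_vP_v$. So $(a_N)\prod_i\delta_i$ is nilpotent in $\T_\infty$, which proves the claim.

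By (O3) and \cite[Example 2.32]{Che}, the $R_x$ are interpolated by a determinant of $G_\infty$ with values in $\T'$. Let $\mathfrak{X}$ be the rigid space of tuples consisting of a determinant of $G_\infty$ lifting that of $\ol R_1$, and of lifts $\alpha_{ij}, z_{ij}$ of the residual values at $x_1$. The generic fibre $\mathfrak{T}$ of $\T'$ is finite over $\mathfrak{X}$.

Inside the absolutely irreducible locus of $\mathfrak{X}$, let $\mathfrak{Y}$ be the set of points $(R,\alpha,z)$ such that:
\begin{itemize}
\item $R$ is de Rham above $p$, with weights in the interval of Theorem \ref{thm_LG};
\item $R$ factors through $\Gamma_\infty$;
\item $R(\Phi_i^at_i^b)$ has eigenvalues $\alpha_{ij}^a(1 + \delta_iz_{ij})^b$, $1 \leq j \leq n$, for all $i, a, b$.
\end{itemize}
By \cite{BC}, $\mathfrak{Y}$ is a closed analytic subset of that locus. We give it the reduced structure; its points over $E[\varepsilon]/(\varepsilon^2)$ are then de Rham as well.

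Every point $x \in \mathfrak{T}$ close to $x_1$ maps to $\mathfrak{Y}$. Indeed, Theorem \ref{thm_LG} applies to $x$, and gives the first condition. The complex $C_N$ has hyperspecial level at $Q_N^c$. So by Theorem \ref{thm_LG}(2), the characters of $\langle\Phi_i,t_i\rangle$ in $\wt R_x$ are the $n$ characters in the third condition, together with $n$ characters trivial on $t_i$. By Proposition \ref{prop_family}(3) and continuity, these $2n$ characters are distinct on $\Phi_i$, and the first $n$ belong to $R_x$. This gives the third condition, and shows that $R_x(t_i^c) = 1$, which is the second.

At $x_1$, a first order deformation of $R$ determines those of $\alpha$ and $z$. So by Proposition \ref{prop_family}(2), the tangent space of $\mathfrak{Y}$ there has dimension at most $nq - l_0$. It follows that $\mathfrak{Y}$ is smooth of this dimension at $x_1$, and that the image of $\mathfrak{T}$ contains a neighbourhood of $x_1$ in $\mathfrak{Y}$.

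Consider the finite \'etale cover of $Y$ which orders the eigenvalues $\alpha_{ij}$ of the $\mathbf{R}(\Phi_i)$. Let $Y'$ be its component through the point matching $x_1$. It is irreducible and surjects onto $Y$. Write the corresponding eigenvalues of $\mathbf{R}(t_i)$ as $1 + \delta_iz_{ij}$. By Proposition \ref{prop_family}(1) we have $|z_{ij}| < 1$, and we get a map $Y' \to \mathfrak{Y}$. The preimage in $Y'$ of the image of $\mathfrak{T}$ is a closed analytic subset with non-empty interior, so it is all of $Y'$.

At a point above $y_0$ we have $R = R_0$ and $z = 0$. So the eigensystem of $R_0$ appears in $H^*(X_U,V)[1/p]$. By Franke's theorem it comes from an isobaric sum of twists of regular algebraic cuspidal representations. As $R_0$ is irreducible, there is only one summand.
\end{proof}

\section{Deduction of Theorems \ref{thmB} and \ref{thmD}}\label{sec_ded}

We prove the following statement. It contains Theorem \ref{thmB}. It also gives Theorem \ref{thmD} and Corollary \ref{corC}, since modular representations have symmetric weights, and are totally odd over totally real fields.

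\begin{theorem}
Let $\rho$ be as in Conjecture \ref{conjA}. Suppose that for every $\tau$ we have $k_\tau \equiv k_{\tau c} \bmod 2$, and that $k_\tau = 1$ implies $k_{\tau c} = 1$. Then $\rho$ is potentially modular, in the sense of Theorem \ref{thmB}.
\end{theorem}
\begin{proof}
If $\rho$ is not strongly irreducible then, being regular, it is induced from a de Rham character of a quadratic extension. It is then modular by automorphic induction. So we assume that $\rho$ is strongly irreducible.

We may also assume that $F$ is CM. Indeed, suppose that $F$ is totally real and that $\rho$ becomes modular over a CM field $F'$. The automorphic representation is $c$-invariant, so it descends to $(F')^+$ by \cite{AC}. One of its two descents corresponds to $\rho$.

\emph{The abelian variety.} The obstruction to finding a square root of $\ol\epsilon\det\ol\rho$ lies in the Brauer group, and dies in a CM extension. After such an extension and a finite order twist, we may assume that $\det\ol\rho = \ol\epsilon^{-1}$, that $\rho$ is everywhere semistable, and that the $p$-adic places of $F^+$ split in $F$. Let $\Sigma$ be the set of places where $\rho$ has non-zero monodromy. Let $\Sigma'$ be the set of $p$-adic places where $\rho$ is crystalline with two equal slopes. We enlarge $F$ so that Proposition \ref{prop_HBAV} provides $\rho_A \equiv \rho \bmod \varpi$ over $F$.

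\emph{The characters.} Enlarge $F^+$ once more, by a totally real extension of degree $8!$ in which the $p$-adic places are inert. The embeddings of $F^+$ then come in batches of $8!$, on each of which the place and the weights of $\rho$ are constant. Choose an imaginary quadratic field $F_0$ and a real biquadratic field $L_0$, such that $p$ splits completely in $F_0L_0$ and this field is linearly disjoint from $F(\zeta_{p^\infty})$. Put $K = F^+F_0$ and $L = FF_0L_0$. Then $\Gal(L/K) \cong (\Z/2)^3$, and the $p$-adic places of $F^+$ split completely in $L$.

Fix an embedding of $F_0$. Each embedding $\kappa$ of $K$ extending it lies below eight embeddings of $L$. Four of them extend some embedding $\tau$ of $F$, and four extend $\tau c$. Put $k = k_\tau$ and $k' = k_{\tau c}$. Let $B_\tau = \{\pm a \pm b\}$ and $B_{\tau c} = \{\pm a' \pm b\}$, where $b$ and a set $B'$ of eight numbers are as follows.
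\[
\begin{array}{l|l|l}
\text{case} & b & B' \\ \hline
k = k' = 1 & 3/2 & B_\tau \cup B_{\tau c} \\
|k-k'| = 2 & k + k' + 1/2 & \{\pm a \pm b \pm (k+k')/4\} \\
\text{otherwise} & 1/2 & \{\pm a \pm k/2\} \cup \{\pm a' \pm k'/2\}
\end{array}
\]
Here $a, a' \in (k+1)/2 + \Z$ are large compared with all the $k_\tau$. We take $a' = a$ if $k \neq k'$, and $a'$ much larger than $a$ if $k = k'$. Our hypothesis on the weights ensures that
\begin{equation}\label{eq_weights}
(B_\tau \pm k/2) \cup (B_{\tau c} \pm k'/2) = B' \pm 1/2
\end{equation}
is a set of $16$ distinct integers. The identity still holds with $B_\tau$ and $B_{\tau c}$ exchanged.

Assign the elements of $B_\tau$ and $B_{\tau c}$ to the embeddings $\sigma | \kappa$ extending $\tau$ and $\tau c$ respectively, and call them $\beta_\sigma$. Assign the elements of $B'$ to all eight, and call them $\beta'_\sigma$. Within a batch, we identify the eight embeddings with the places of $L$ they induce, and we use every possible assignment equally often. Put $\beta_{\sigma c} = -\beta_\sigma$ and $\beta'_{\sigma c} = -\beta'_\sigma$. Then $\beta$ and $\beta'$ have mean zero at each $p$-adic place of $L$.

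Let $\mu_\sigma$ be the mean of the two $\sigma$-Hodge--Tate weights of $\rho$. Since $\det\rho$ is an algebraic Hecke character, $\mu_\sigma + \mu_{\sigma c}$ is constant. So there are geometric characters $\chi, \chi'$ of $G_L$ with the integer weights $\beta_\sigma - \mu_\sigma$ and $\beta'_\sigma - 1/2$. Twisting by Teichm\"uller characters, we make both trivial modulo $\varpi$. Define
\[ R_0 = \Ind_{G_L}^{G_K}(\rho \otimes \chi), \qquad R_1 = \Ind_{G_L}^{G_K}(\rho_A \otimes \chi'). \]
We check the hypotheses of Theorem \ref{thm_lifting} over $K$. The two representations are congruent. By \eqref{eq_weights} they are regular, with the same weights. The representation $R_1$ is pure, as it comes from an abelian variety and a Hecke character. To get (4) over a CM extension $K'/K$, apply Proposition \ref{prop_HBAV}(4) over $F \cdot (K')^+$, and then use soluble base change and automorphic induction \cite{AC}.

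\emph{Bigness.} Let $R$ be $R_0$ or $R_1$, and let $\mathbf{G}$ be the Zariski closure of $R(G_{K(\zeta_{p^\infty})})$. Its identity component acts on each of the eight planes of $R|_{G_L}$ through a group containing $\SL_2$. The connected centre of $\mathbf{G}^0$ acts on them through characters $z_1,\dots,z_8$.

There is no relation $z_i = z_j$ or $z_iz_j = z_kz_l$ with distinct indices. Indeed, because all assignments were used, the corresponding ratio of determinants has a non-zero Hodge--Tate weight. Its weights change sign under $c$, so they are not constant, and it has infinite order on $G_{L(\zeta_{p^\infty})}$. In particular the planes are pairwise non-isomorphic, and $R$ is irreducible on $G_{K(\zeta_{p^\infty})}$.

Each component of $\mathbf{G}$ contains an element $g$ preserving a pinning of $\mathbf{G}^0$. It commutes with the sum $\nu$ of the positive coroots, and it either fixes all the planes or exchanges them in pairs. For $z$ in the connected centre, the eigenvalues of $g\nu(t)z$ are constant multiples of $z_it^{\pm1}$ in the first case, and of $\pm(z_iz_j)^{1/2}t^{\pm1}$ in the second. They are distinct for general $t$ and $z$. So the elements with distinct eigenvalues are Zariski dense in every component, and $R$ is big.

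\emph{Places $v \nmid p$.} Over a finite extension of $K_v$, the two representations are sums of eight corresponding planes. By the choice of $\Sigma$, two corresponding planes are either both unramified, or both unramified twists of the non-split extension of $\epsilon^{-1}$ by $1$. After a further extension, the unramified Frobenius matrices or twisting characters are trivial modulo $p$, and we can join them linearly. So $R_0$ and $R_1$ are linked at $v$.

\emph{Places $v | p$.} We work over a large finite extension of $K_v$. Let $u$ be one of the two places of $F$ above $v|_{F^+}$. Consider the four summands $\rho_u \otimes \chi_w$ of $R_0$, and the corresponding summands of $R_1$. If $\rho_u$ is not crystalline, each of these has a single string, of dimension $2$ and slope $0$. If $\rho_u$ is crystalline with equal slopes, they are all crystalline with slopes $0,0$.

In the remaining case the summands of $R_0$ have slopes $\pm s$ for some $s > 0$, while those of $R_1$ have slopes $\pm 1/2$. By weak admissibility, $2s$ is at most the mean of the $k_\tau$ above $u$. Over a field of sufficiently divisible degree, we can therefore distribute the weights of $\rho_u$ between two crystalline characters $\psi_1, \psi_2$ so that these have the slopes of $\rho_u$. Theorem \ref{thm_local}(1) gives $\rho_u \approx \psi_1 \oplus \psi_2$. If $w \mapsto w^*$ permutes the four places without fixed points, then
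\[ \bigoplus_w \rho_u \otimes \chi_w \approx \bigoplus_w (\psi_1\chi_w \oplus \psi_2\chi_{w^*}). \]
Each summand on the right is regular with slopes $\pm s$. The mean difference of its weights exceeds $\max(2s,1)$, because $a$ and $a'$ are large. By Theorem \ref{thm_local}(2), we can move its slopes to $\pm 1/2$.

Thus $R_0|_{G_{K_v}}$ is equivalent under $\approx$ to a representation with the same weights and strings as $R_1|_{G_{K_v}}$. By Theorem \ref{thm_local}(1) and Lemma \ref{lem_chain}, the two are linked.

\emph{Conclusion.} Theorem \ref{thm_lifting} shows that $R_0$ is modular over a CM field $K'$ linearly disjoint from $L$ over $K$. Its automorphic representation is isomorphic to its twist by each character of $\Gal(LK'/K')$. By \cite{AC}, it is induced from a quadratic subextension, and the inducing representation is a twist of a regular algebraic cuspidal one. Comparing Galois representations, the two irreducible summands of $R_0$ over that subextension are modular. After three such steps, $\rho \otimes \chi$ is modular over the CM field $LK'$, and hence so is $\rho$.
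\end{proof}

\end{document}
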